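\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capD}{\operatorname{cap}(D)}
\newcommand{\Gh}{\widehat G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Large deviations and macroscopic twisting\\ in the ordered phase of the XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
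\maketitle
\begin{abstract}
We study the nearest-neighbor XY model on $\Z^d$, $d\ge3$, in a magnetized
pure state. At all but countably many temperatures in the ordered phase,
we prove that the spin field at scale $L$ satisfies a large-deviation
principle with speed $L^{d-2}$. A profile of finite rate has modulus equal
to the spontaneous magnetization, and its rate is a stiffness constant
times the Dirichlet energy of its angle. This is the counterpart of the
Wulff construction for a continuous symmetry. We deduce the exact cost of a
magnetization deficit in a bounded domain and show that the conditioned field
follows one of two mirror-image solutions of a sine-Gordon equation.
The proof uses the Lee--Yang theorem, reflection positivity and
correlation inequalities, and requires no low-temperature expansion.
\end{abstract}

\section{Introduction and result}

An ordered ferromagnet can be conditioned to have too little magnetization
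in a large region. The Ising model responds by forming a droplet of the
opposite phase. The Wulff construction identifies its shape and its cost,
which is of surface order~\cite{DKS,Bod,CP}. When the symmetry is
continuous, the surface tension vanishes, as Fr\"ohlich and
Pfister~\cite{FP} proved. Spin-wave theory predicts instead that the local
magnetization keeps its length and turns slowly, at a cost proportional to
the Dirichlet energy of its direction; see Fisher, Barber and
Jasnow~\cite{FBJ}. The problem is to derive this free energy from the lattice
model at a fixed temperature, where vortices of every size occur.
We solve it for the XY model.

Fix $d\ge3$, write $\n(a)=(\cos a,\sin a)$, and let $S_x=\n(\theta_x)$.
On the torus $\T_N=(\Z/N\Z)^d$, with $N$ even, the XY model in a field
$H:\T_N\to\R^2$ has density
\begin{equation}\label{eq:density}
 \frac1{Z_N(H)}\exp\Bigl\{\beta\sum_{\{x,y\}:\,x\sim y}S_x\cdot S_y
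        +\sum_xH_x\cdot S_x\Bigr\}
\end{equation}
with respect to independent uniform angles. Let $\mu$ be the zero-field
Gibbs measure on $\Z^d$ obtained from boundary angles equal to zero. Set
$m=\mu(\cos\theta_0)$ and $\beta_c=\inf\{\beta:m>0\}$, which is finite
by~\cite{FSS}.

The profile at scale $L$ is the step function
$X_L(y)=S_{\lfloor Ly\rfloor}$. It belongs to
\[
 \X=\{f\in L^\infty(\R^d;\R^2):|f|\le1\},
\]
which is compact and metrizable in the weak-$*$ topology. Let
$\dot H^1=\{\vartheta\in L^{2d/(d-2)}(\R^d):\nabla\vartheta\in L^2\}$.
An element of $\X$ has at most one representation as $m\,\n(\vartheta)$
with $\vartheta\in\dot H^1$ when $m>0$.

\begin{theorem}\label{thm:main}
For all but countably many $\beta>\beta_c$ there is a constant
$\rho\in[\beta m^2,\beta]$ such that, under $\mu$, the profiles $X_L$
satisfy a large-deviation principle on $\X$ with speed $L^{d-2}$ and good
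rate function
\begin{equation}\label{eq:rate}
 I(f)=
 \begin{cases}
  \displaystyle\frac\rho2\int_{\R^d}|\nabla\vartheta|^2,
       &f=m\,\n(\vartheta),\quad\vartheta\in\dot H^1,\\
  +\infty,&\text{otherwise}.
 \end{cases}
\end{equation}
\end{theorem}

The stiffness $\rho$ is characterized in Proposition~\ref{prop:stiff}
by the response to a weak field. There is no smallness condition on
$\vartheta$, which may wind around the circle any number of times.

Now let $D\subset\R^d$ be bounded, open and nonempty. For $s\in(-1,1)$, set
\[
 \Omega_L=\Bigl\{\frac1{|D|}\int_DX_L\cdot\n(0)\le sm\Bigr\},
\]
\begin{equation}\label{eq:variational}
 E_D(s)=\frac12\inf\Bigl\{\int_{\R^d}|\nabla\vartheta|^2:
     \vartheta\in\dot H^1,\ \frac1{|D|}\int_D\cos\vartheta\le s\Bigr\},
\end{equation}
and let
$\capD=\frac12\inf\{\int|\nabla\phi|^2:\phi\in\dot H^1,\ \phi\ge1
\text{ a.e.\ on }D\}$.

\begin{corollary}\label{cor:shape}
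For $\beta$ as in Theorem~\ref{thm:main},
\begin{equation}\label{eq:cost}
 \lim_{L\to\infty}\frac{\log\mu(\Omega_L)}{L^{d-2}}=-\rho E_D(s),
 \qquad\text{and}\qquad \lim_{s\downarrow-1}E_D(s)=\pi^2\capD .
\end{equation}
Under $\mu(\,\cdot\mid\Omega_L)$, the profile $X_L$ converges in
distribution to $m\,\n(\sigma\vartheta_s)$. Here $\sigma$ is a uniform
random sign and $\vartheta_s$ is the unique positive minimizer in
\eqref{eq:variational}. It takes values in $(0,\pi)$ and solves
$-\Delta\vartheta_s=\lambda\one_D\sin\vartheta_s$ for some $\lambda>0$.
\end{corollary}

Large deviations at speed $L^{d-2}$ are known for Gaussian
fields~\cite{BD} and for the spherical model~\cite{Pat}. For the XY model,
Gaussian domination~\cite{FSS} gives an upper bound at this speed, but with
the bare coupling and with no constraint on the modulus. At sufficiently low
temperature, spin-wave asymptotics for two-point functions were obtained by
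Balaban and O'Carroll~\cite{BOC} for vector spin models and by Dario and
Wu~\cite{DW} for the Villain model. We know of no earlier identification of
the rate function for the XY model at any fixed positive temperature.

The main difficulty is that a twist of order one might be cheaper than
linear response predicts, for example through large vortex loops.
The Lee--Yang theorem excludes this. Its zero-free region is a cone, so
Taylor expansions remain under control for fields of order $L^{-2}$.
The chessboard estimate then bounds the cost of any profile from below by
linear responses in small cubes. A correlation inequality bounds the same
cost from above by linear response. Finally, the response has a scaling limit
because weak fields turn the magnetization almost without changing its length.

\section{The inputs from positivity and analyticity}

Throughout, $\beta>\beta_c$, and $c,C$ denote positive constants that may
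depend on $d$ and $\beta$. Write $\langle\cdot\rangle_{N,H}$ for expectation
under \eqref{eq:density}, and abbreviate the constant field $(h,0)$ to $h$.
Let $p_N(H)=N^{-d}\log Z_N(H)$. For periodic $H$, let $p(H)$ be its limit,
and put $P(\beta)=p(0)$. The symbol $\av$ denotes an average over sites.
The lattice operator $-\Delta$ has symbol
$\omega(k)=2\sum_j(1-\cos k_j)$.

We use three groups of classical results. Part~(a) is due to
Ginibre~\cite{Gin}, Messager, Miracle-Sol\'e and Pfister~\cite{MMP}, and
Fr\"ohlich and Pfister~\cite{FP}. Part~(b) is from~\cite{FSS,FILS}.
Part~(c) is the two-component Lee--Yang theorem; see Lieb and
Sokal~\cite[Section~4]{LS} and the earlier work of Dunlop~\cite{Dun}.

\begin{proposition}\label{prop:inputs}
\begin{enumerate}
\item[(a)] For $h>0$, the measures $\langle\cdot\rangle_{N,h}$ converge
to a measure $\mu_h$, and $\mu_h\to\mu$ as $h\downarrow0$. The measure $\mu$
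is ergodic under translations and invariant under $\theta\mapsto-\theta$.
The magnetization $m_N(h)=\langle\cos\theta_0\rangle_{N,h}$ is nondecreasing
in $h$ and $\beta$, and
$\langle\cos\theta_x\cos\theta_y\rangle_{N,h}\ge m_N(h)^2$.
If $P'(\beta)$ exists, every translation-invariant zero-field Gibbs measure
is a mixture of rotations of $\mu$.
\item[(b)] For $h\ge0$, the measure $\langle\cdot\rangle_{N,h}$ is
reflection positive in coordinate hyperplanes through sites and through
midpoints of edges. If $g:\T_N\to\R^2$ has sum zero, then
\begin{equation}\label{eq:GD}
 \log\bigl\langle e^{\sum_xg_x\cdot S_x}\bigr\rangle_{N,h}
       \le\frac1{2\beta}\bigl(g,(-\Delta)^{-1}g\bigr).
\end{equation}
If $2\ell$ divides $N$ and $F_z\ge0$ depends only on the spins in the cube
$\ell z+\{0,\ldots,\ell-1\}^d$, then
$\langle\prod_zF_z\rangle_{N,h}\le
\prod_z\langle\widetilde F_z\rangle_{N,h}^{(\ell/N)^d}$.
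Here the cubes are distinct, and $\widetilde F_z$ is the product of the
reflected copies of $F_z$ in all cubes of the torus.
\item[(c)] For complex fields, $Z_N(H)\ne0$ whenever
$\Re H_x^1>|\Im H_x^2|$ for every $x$.
\end{enumerate}
\end{proposition}

Write $m(h)=\lim_Nm_N(h)$, so that $m(h)\downarrow m$ as $h\downarrow0$.
Let $M_r(x)$ be the average spin in $x+\{0,\ldots,r-1\}^d$.
Inequality \eqref{eq:GD} passes to $\mu$. Given any finitely supported $g$,
cancel its sum by a constant on a cube of side $R$, and let $R\to\infty$.
Ergodicity and $d\ge3$ give
\begin{equation}\label{eq:GDmu}
 \log\mu\bigl(e^{\sum_xg_x\cdot(S_x-m\n(0))}\bigr)
       \le\frac1{2\beta}\bigl(g,(-\Delta)^{-1}g\bigr),
 \qquad \mu\bigl(|M_r-m\n(0)|^2\bigr)\le Cr^{2-d}.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $1\le r\le R$, let $V$ be finite, and put
$Q_V=\sum_{x\in V}|M_r(x)-M_R(x)|^2$. Then
\[
 \log\mu\bigl(e^{cQ_V/R^2}\bigr)\le C|V|r^{2-d}R^{-2}.
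\]
The same bound holds for $\langle\cdot\rangle_{N,0}$ and $V=\T_N$ when $N$
is large enough in terms of $R$.
\end{lemma}
\begin{proof}
Write $Q_V=|TS|^2$ with $T$ linear, and let
$W=\beta^{-1}T(-\Delta)^{-1}T^*$. The symbol of $S\mapsto M_r-M_R$ has
modulus at most $CR|k|$, so $\|W\|\le CR^2$. The decay of the Green function
gives $\operatorname{Tr}W\le C|V|r^{2-d}$. For a standard Gaussian vector $\xi$,
we have $e^{tQ_V}=\E e^{\sqrt{2t}\,\xi\cdot TS}$, and $T^*\xi$ has sum zero.
By \eqref{eq:GD}, the expectation of $e^{tQ_V}$ is therefore at most
$\det(1-2tW)^{-1/2}\le e^{2t\operatorname{Tr}W}$ when $4t\|W\|\le1$.
\end{proof}

Next consider a general weight $\exp\sum_aJ_a\cos(q_a\cdot\theta-A_a)$,
with finitely many couplings $J_a\ge0$, integer vectors $q_a$ and real
phases $A_a$. Denote its partition function by $Z[A]$, and put
\[
 F(A)=\log\frac{Z[0]}{Z[A]},\qquad
 \Gamma_A(q)=\langle\cos(q\cdot\theta)\rangle_A,\qquad
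 \delta(q)=\Gamma_0(q)-\Gamma_A(q).
\]
The following lemma uses Ginibre's duplication of variables. Part~(i) is
the inequality of~\cite{MMP}. The doubling inequality behind~(ii) is the XY
analogue of one of Regev and Stephens-Davidowitz~\cite{RSD}.

\begin{lemma}\label{lem:ginibre}
For integer vectors $q,q'$ and real $b$:
\begin{enumerate}
\item[(i)] $\langle\cos(q\cdot\theta-b)\rangle_A\le\Gamma_0(q)$.
Hence $F(A)$ is nonnegative and nondecreasing in each $J_a$.
\item[(ii)] $F(A)\le\frac12\frac{d^2}{dt^2}F(tA)\big|_{t=0}$.
\item[(iii)]
$|\Gamma_0(q)\Gamma_A(q')-\Gamma_A(q)\Gamma_0(q')|\le\sqrt{2\delta(q-q')}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The substitution $\theta=\phi+\phi'$, $\theta'=\phi-\phi'$ preserves Haar
measure and gives
\[
 Z[A+B]\,Z[A-B]=\iint\exp\Bigl\{\sum_a2J_a\cos(q_a\cdot\phi-A_a)
            \cos(q_a\cdot\phi'-B_a)\Bigr\}\,d\phi\,d\phi'.
\]
Expanding the exponential shows that this is a positive semidefinite kernel
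in $(A,B)$. Cauchy--Schwarz at $(A,0)$ yields $Z[A]^4\le Z[2A]Z[0]^3$,
that is, $F(2A)\le4F(A)$. Thus $F(A)\le4^jF(2^{-j}A)$ for all $j$.
Since $F$ is smooth and even, (ii) follows.

Let $\theta,\theta'$ be independent samples with phases $A$ and $0$. Their
joint weight is the integrand above with both arguments equal to $A/2$.
For this weight, $(u,v)\mapsto\E[u(\phi)v(\phi')]$ is a positive
semidefinite symmetric form on real functions. Now
\[
 \cos(q\cdot\theta')-\cos(q\cdot\theta-b)
       =2\sin(q\cdot\phi-b/2)\sin(q\cdot\phi'-b/2).
\]
This proves the inequality in (i), and hence $\partial F/\partial J_a\ge0$.
It also gives $\delta(q)=2\E[\sin(q\cdot\phi)\sin(q\cdot\phi')]$. Finally,
\[
 2\sin((q+q')\cdot\phi)\sin((q-q')\cdot\phi')
   =\cos(q\cdot\theta'+q'\cdot\theta)-\cos(q\cdot\theta+q'\cdot\theta').
\]
As $\theta'$ and $-\theta'$ have the same law, the expectation of the right
side is the difference in~(iii). Apply Cauchy--Schwarz and
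$\delta(q+q')\le2$.
\end{proof}

The transverse correlation
$G_{N,h}(x)=\langle\sin\theta_0\sin\theta_x\rangle_{N,h}$ is nonnegative,
because given all the cosines, the signs of the sines form a ferromagnetic
Ising model. Let $\Gh_{N,h}(k)=\sum_xG_{N,h}(x)e^{ik\cdot x}$. For $h>0$, let
$F_h(\alpha)=\log Z_N(h)-\log Z_N(h\n(\alpha))$ be the cost of turning the
field by the angles $\alpha_x$. Its Hessian at zero has symbol
\begin{equation}\label{eq:hessian}
 \Sigma_{N,h}(k)=hm_N(h)-h^2\Gh_{N,h}(k)\ge0,
\end{equation}
and rotation invariance gives $\Gh_{N,h}(0)=m_N(h)/h$.
Substituting $\theta+t\alpha$ for $\theta$ and using Jensen's inequality,
\[
 2F_h(\alpha)\le\beta t^2(\alpha,-\Delta\alpha)+hm_N(h)(1-t)^2(\alpha,\alpha).
\]
Optimizing $t$ for a plane wave gives the lower bound below, which is
Mermin's inequality~\cite{Mer}. The upper bound comes from \eqref{eq:GD}:
\begin{equation}\label{eq:twosided}
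 \frac{m_N(h)^2}{hm_N(h)+\beta\omega(k)}\le\Gh_{N,h}(k)
       \le\frac1{\beta\omega(k)}.
\end{equation}
At the smallest nonzero momenta, the lower bound shows that the probability
distributions $hG_{N,h}/m_N(h)$ have second moments bounded in $N$.
They are therefore tight, and $\Gh_{N,h}$ converges uniformly to the Fourier
transform $\Gh_h$ of $G_h(x)=\mu_h(\sin\theta_0\sin\theta_x)$.
Both \eqref{eq:hessian} and \eqref{eq:twosided} hold without the
subscript~$N$.

Bounds on correlations are a classical use of the Lee--Yang theorem;
see~\cite{FR}. We need a version that is uniform as the field tends to zero.

\begin{lemma}\label{lem:LY}
Let $h>0$, and let $H,v$ be real fields with $H_x^1\ge h$ and $|v_x|\le h$
for all $x$. The functions
$\zeta_x^\pm(t)=\langle e^{\pm i\theta_x}\rangle_{N,H+tv}$ are holomorphic
in $|t|<1$, and all their Taylor coefficients have modulus at most $2$.
\end{lemma}
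\begin{proof}
Write $H_x\cdot S_x=z_x^+e^{i\theta_x}+z_x^-e^{-i\theta_x}$, where
$z_x^\pm=(H_x^1\mp iH_x^2)/2$. The region in
Proposition~\ref{prop:inputs}(c) is $\{\Re z_x^\pm>0\text{ for all }x\}$,
and it contains $H+tv$ for complex $|t|<1$.
Fix all variables in this region except $z=z_x^+$. Integration over
$\theta_x$ produces $\sum_j(z+a)^jb^j/j!^2$, where $a,b$ are bounded
functions of the other spins. So $Z_N$ is an entire function of $z$ of order
at most $1/2$, and its zeros $z_j$ have $\Re z_j\le0$. By Hadamard's theorem,
$\zeta_x^+=\partial_z\log Z_N=\sum_j(z-z_j)^{-1}$ has nonnegative real part.
The same holds for $\zeta_x^-$. Since $|\zeta_x^\pm(0)|\le1$,
Carath\'eodory's coefficient bound finishes the proof.
\end{proof}

Let $g$ be real and periodic, with $0<\|g\|_\infty\le h/2$, and take
$H=(h,0)$ and $v=(0,hg/\|g\|_\infty)$. The function $p_N(H+tv)$ is even in
$t$, and its derivative has Taylor coefficients bounded by $2h$. Also
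$p(h)-p(0)\le hm(h)$ by convexity. Evaluation at $t=\|g\|_\infty/h$ gives
\begin{equation}\label{eq:taylor}
 p((h,g))-p(0)\le hm(h)+\tfrac12\av\bigl(g\,(G_h*g)\bigr)
                 +Ch^{-3}\|g\|_\infty^4 .
\end{equation}

\section{The angular capacity problem}

We first solve \eqref{eq:variational} and deduce the corollary from the
theorem. To show that all components of $D$ turn the same way, we use the
equality-case argument of Pei~\cite{Pei} for the vector capacity problem:
pass to a modulus, prove that it is positive, and divide by it.

\begin{lemma}\label{lem:minimizers}
The minimizers in \eqref{eq:variational} are exactly $\pm\vartheta_s$,
where $\vartheta_s$ has the properties stated in
Corollary~\ref{cor:shape}. The infimum is unchanged if the constraint is
made strict, and $E_D(s)\to\pi^2\capD$ as $s\downarrow-1$.
\end{lemma}
\begin{proof}
A minimizer $\vartheta$ exists by weak compactness and Rellich's theorem.
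It satisfies the constraint with equality, since otherwise it could be
multiplied by a number below one. The function $v=\dist(\vartheta,2\pi\Z)$
takes values in $[0,\pi]$ and has the same cosine and energy.
For $0\le\phi\in C_c^\infty$ and $t>0$, the function $\min(v+t\phi,\pi)$ is
admissible, so $\int\nabla v\cdot\nabla\phi\ge0$. Thus $v$ is superharmonic.
It is nonzero, hence positive.

Because $s>-1$, it follows that $\one_D\sin v\ne0$, so the constraint has
nonzero derivative at $v$. This proves the claim about strict inequality.
It also gives $-\Delta v=\lambda\one_D\sin v$ with a multiplier
$\lambda>0$. Hence $v$ is the Newtonian potential of a bounded nonnegative
function of compact support. It is $C^1$, with $v\asymp|y|^{2-d}$ and
$|\nabla v|=O(|y|^{1-d})$ at infinity. As $(-\Delta+\lambda)(\pi-v)\ge0$,
the strong maximum principle gives $v<\pi$. Therefore
$\sin\vartheta/\sin v$ belongs to $H^1_{\rm loc}(\R^d)$. It takes only the
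values $\pm1$, so it is constant, and $\vartheta=\pm v$.

Let $v_1,v_2$ be positive minimizers with $\lambda_1\le\lambda_2$.
The bounded function $u=v_1/v_2$ satisfies
\[
 -\operatorname{div}(v_2^2\nabla u)=\one_Dv_1v_2
   \Bigl(\lambda_1\frac{\sin v_1}{v_1}-\lambda_2\frac{\sin v_2}{v_2}\Bigr),
\]
and the right side is negative on $D\cap\{u>1\}$. Test the equation with
$(u-1)_+$. There is no contribution at infinity, since
$v_2^2\nabla u=O(|y|^{3-2d})$. We obtain $v_1\le v_2$ on $D$, and equality
in both constraints forces $v_1=v_2$ there. The potential representation now
gives $\lambda_1=\lambda_2$ and $v_1=v_2$ everywhere.

Finally, the test functions $\pi\min(\phi,1)$ with $\phi\ge1$ on $D$ give
$E_D(s)\le\pi^2\capD$. Every weak limit of $\vartheta_s$ as $s\downarrow-1$
equals $\pi$ on $D$, which gives the opposite inequality in the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
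The event $\Omega_L$ says that $X_L$ lies in a fixed closed set. By
Lemma~\ref{lem:minimizers}, the infimum of $I$ is $\rho E_D(s)$ both on this
set and on its interior. Theorem~\ref{thm:main} gives \eqref{eq:cost}.
After removing open neighborhoods of the two points $m\,\n(\pm\vartheta_s)$,
we are left with a compact set on which the infimum is strictly larger.
So the conditional laws concentrate at these two points. The symmetry
$\theta\mapsto-\theta$ gives them equal weight.
\end{proof}

\section{Freezing of the modulus}

In this section and the next, we assume that $P'(\beta)$ exists and that the
conclusion of Proposition~\ref{prop:stiff} holds. This excludes countably
many $\beta$. With $U$ ranging over open neighborhoods of $f$, define
\[
 I_-(f)=\sup_U\liminf_{L\to\infty}\frac{-\log\mu(X_L\in U)}{L^{d-2}},
\]
and define $I_+$ in the same way with $\limsup$. Both functions are lower
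semicontinuous. As $\X$ is compact, $I_-\ge I$ implies the upper bound for
closed sets, while $I_+\le I$ implies the lower bound for open sets.
Together they give $I=I_\pm$ and prove Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:modulus}
If $I_-(f)<\infty$, then $f=m\,\n(\vartheta)$ for some
$\vartheta\in\dot H^1$.
\end{lemma}
\begin{proof}
Let $B$ be a cube centered at zero, let $V_L=LB\cap\Z^d$, and let
$f_\varepsilon(y)$ be the average of $f$ over $y+[0,\varepsilon]^d$.
The functional
\[
 \mathcal G_\varepsilon(f)=\frac1{|B|}\int_B\bigl||f_\varepsilon|-m\bigr|
\]
is continuous on $\X$. With $R=\lfloor\varepsilon L\rfloor$, its value at
$X_L$ differs from $\av_{V_L}\bigl||M_R|-m\bigr|$ by $o(1)$, uniformly in
the spins. Fix $\eta>0$ and an integer $r$. For large $L$, the event
$\mathcal G_\varepsilon(X_L)>3\eta$ implies
\begin{equation}\label{eq:alternative}
 \av_{V_L}\bigl||M_r|-m\bigr|>\eta
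 \qquad\text{or}\qquad Q_{V_L}>\eta^2|V_L|.
\end{equation}

Choose $r$ large, depending on $\eta$ but not on $\varepsilon$.
By Lemma~\ref{lem:blocks}, the second event has probability at most
$\exp\{-c\eta^2|B|\varepsilon^{-2}L^{d-2}\}$. By \eqref{eq:GDmu} and
Proposition~\ref{prop:inputs}(a), the rotation-invariant observable
$\bigl||M_r|-m\bigr|$ has mean at most $\eta/2$ under every
translation-invariant Gibbs measure. The empirical field of $\mu$ on cubes
obeys a large-deviation upper bound at volume speed, with a good rate function
that vanishes only on those measures~\cite{FO,Oll}. Hence the first event in
\eqref{eq:alternative} has probability exponentially small in $L^d$.

Suppose that $|f|\ne m$ on a subset of $B$ of positive measure. Then for some
$\eta>0$ we have $\mathcal G_\varepsilon(f)>3\eta$ for all small
$\varepsilon$. Thus $I_-(f)\ge c\eta^2|B|\varepsilon^{-2}$ for all small
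$\varepsilon$, a contradiction. So $|f|=m$ almost everywhere.

Next apply \eqref{eq:GDmu} to $L^{-2}g(x/L)$, with
$g\in C_c^\infty(\R^d;\R^2)$. The exponential Chebyshev inequality gives
\[
 I_-(f)\ge\int g\cdot(f-m\n(0))-\frac1{2\beta}\int g\cdot(-\Delta)^{-1}g,
\]
now with the continuum Laplacian. By duality, both coordinates of
$f-m\n(0)$ lie in $\dot H^1$. A circle-valued $H^1$ map on a ball has a
real $H^1$ lift, unique modulo $2\pi$~\cite{BZ}. Hence $f=m\,\n(\vartheta)$
with $\nabla\vartheta\in L^2(\R^d)$. By the Sobolev inequality,
$\vartheta-a\in\dot H^1$ for some constant $a$. Then $\n(a)-\n(0)$ lies in
$L^{2d/(d-2)}$, so $a\in2\pi\Z$.
\end{proof}

\section{The sharp cost of a twist}

Both bounds rely on the following limit, established in
Proposition~\ref{prop:stiff}: for all $K>0$ and $\kappa\in\R^d$,
\begin{equation}\label{eq:pole}
 \lim_{L\to\infty}L^{-2}\,\Gh_{K/L^2}(\kappa/L)=\frac{m^2}{mK+\rho|\kappa|^2}.
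\end{equation}

\begin{lemma}\label{lem:upper}
$I_-\ge I$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:modulus}, we may take $f=m\,\n(\vartheta)$ with
$\vartheta\in\dot H^1$. Let $Y=(0,1)^d$ and fix $\varepsilon>0$.
For $z\in\Z^d$, let $a_z$ be the mean of $\vartheta$ on $\varepsilon(z+Y)$,
and put
\[
 w_z(y)=\varepsilon^{-1}\bigl(\vartheta(\varepsilon(z+y))-a_z\bigr),
 \qquad y\in Y.
\]
A cosine polynomial is a finite linear combination of the Neumann
eigenfunctions $\prod_j\cos(\pi n_jy_j)$. For finitely many $z$, choose such
a polynomial $\varphi_z$, and suppose that
$g_z=\varphi_z-(\rho/m)\Delta\varphi_z$ satisfies
$\varepsilon\|g_z\|_\infty\le1/2$.
With $\ell=\lfloor\varepsilon L\rfloor$, define the periodic field
\[
 H^z_x=\ell^{-2}\bigl[\n(a_z)+\varepsilon g_z(y)\,\n(a_z+\pi/2)\bigr],
 \qquad y=\ell^{-1}\bigl(x+(\tfrac12,\ldots,\tfrac12)\bigr)-z.
\]
It is invariant under reflections in the faces of the lattice cube
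$V^z=\ell z+\{0,\ldots,\ell-1\}^d$. Apply the chessboard estimate of
Proposition~\ref{prop:inputs}(b), and let $N\to\infty$ and then
$h\downarrow0$. This gives
\[
 \log\mu\Bigl(\exp\sum_z\sum_{x\in V^z}H^z_x\cdot S_x\Bigr)
       \le\ell^d\sum_z\bigl(p(H^z)-p(0)\bigr).
\]
The pressure is unchanged by a global rotation of the field. We can therefore
use \eqref{eq:taylor} with $h=\ell^{-2}$, and then \eqref{eq:pole} with
$K=1$ for each of the finitely many plane waves in $g_z$. The result is
\[
 \limsup_{\ell\to\infty}\ell^2\bigl(p(H^z)-p(0)\bigr)\le
 m+\frac{\varepsilon^2}2\int_Y\bigl(m\varphi_z^2+\rho|\nabla\varphi_z|^2\bigr)
       +C\varepsilon^4\|g_z\|_\infty^4 .
\]
On the other hand, $L^{2-d}\sum_{x\in V^z}H_x^z\cdot S_x$ is, up to a
uniform $o(1)$, a fixed continuous linear functional of $X_L$. Its value at
$f$ is
$m\varepsilon^{d-2}\int_Y(\cos\varepsilon w_z+\varepsilon g_z\sin\varepsilon w_z)$.
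Chebyshev's inequality yields
$I_-(f)\ge\varepsilon^d\sum_z\mathcal E_\varepsilon(w_z,\varphi_z)$,
where, with $g=\varphi-(\rho/m)\Delta\varphi$,
\[
 \mathcal E_\varepsilon(w,\varphi)=
 m\int_Y\Bigl(g\,\frac{\sin\varepsilon w}\varepsilon-\frac{w^2}2\Bigr)
 -\frac12\int_Y\bigl(m\varphi^2+\rho|\nabla\varphi|^2\bigr)
 -C\varepsilon^2\|g\|_\infty^4 .
\]
The cubes and their polynomials can be chosen independently. Hence
$I_-(f)\ge\int_{\R^d}e_\varepsilon$, where on $\varepsilon(z+Y)$ the function
$e_\varepsilon$ is the positive part of the supremum of
$\mathcal E_\varepsilon(w_z,\varphi)$ over the allowed $\varphi$.

Let $\varepsilon\to0$ along a sequence. For almost every $u\in\R^d$,
Lebesgue differentiation and the Poincar\'e inequality show that the function
$w_z$ of the cube containing $u$ converges in $H^1(Y)$ to an affine function
$w$ with gradient $\nabla\vartheta(u)$. Any fixed $\varphi$ is eventually
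allowed. Its normal derivative vanishes on $\partial Y$, so integration by
parts gives
\[
 \mathcal E_\varepsilon(w_z,\varphi)\longrightarrow
 \frac\rho2|\nabla\vartheta(u)|^2
 -\frac12\int_Y\bigl(m(w-\varphi)^2+\rho|\nabla(w-\varphi)|^2\bigr).
\]
Cosine polynomials are dense in $H^1(Y)$. Thus
$\liminf e_\varepsilon\ge\frac\rho2|\nabla\vartheta|^2$ almost everywhere,
and Fatou's lemma gives the claim.
\end{proof}

\begin{lemma}\label{lem:lower}
$I_+\le I$.
\end{lemma}
\begin{proof}
Since $I_+$ is lower semicontinuous and $C_c^\infty$ is dense in $\dot H^1$,
it suffices to treat $f=m\,\n(\vartheta)$ with $\vartheta\in C_c^\infty$.
Let $U$ be an open neighborhood of $f$. Choose $\eta>0$ and a cube $B$
containing the support of $\vartheta$ such that $U$ contains every
$f'\in\X$ with $\|f'-f\|_{L^2(B)}<\eta$. Put $V_L=LB\cap\Z^d$,
$\alpha_x=\vartheta(x/L)$ and $h=K/L^2$.

On a large torus, Lemma~\ref{lem:ginibre}(ii) bounds $F_h(\alpha)$ by half
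the quadratic form with symbol \eqref{eq:hessian}. By part~(i) of that lemma,
the bound persists if the field outside $V_L$ is lowered to $h'<h$.
Letting $N\to\infty$ and $h'\downarrow0$ gives
\[
 \log\mu\bigl(e^{h\sum_{V_L}\cos\theta_x}\bigr)
 -\log\mu\bigl(e^{h\sum_{V_L}\cos(\theta_x-\alpha_x)}\bigr)
 \le\frac12\int_{[-\pi,\pi]^d}\Sigma_h(k)|\widehat\alpha(k)|^2
       \frac{dk}{(2\pi)^d}.
\]
The first logarithm is at least $hm|V_L|$ by Jensen's inequality.
We have $0\le L^2\Sigma_h\le K$, and \eqref{eq:pole} gives
\begin{equation}\label{eq:sigma}
 L^2\Sigma_{K/L^2}(\kappa/L)\longrightarrow
       \frac{mK\rho|\kappa|^2}{mK+\rho|\kappa|^2}\le\rho|\kappa|^2 .
\end{equation}
Moreover, $L^{-d}\widehat\alpha(\kappa/L)$, restricted to
$[-\pi L,\pi L]^d$, converges in $L^2$ to $\widehat\vartheta(\kappa)$.
With $\Lambda(f')=\int_B(f'\cdot\n(\vartheta)-m)$, we conclude that for
every $K>0$,
\begin{equation}\label{eq:tilt}
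 \liminf_{L\to\infty}L^{2-d}\log\mu\bigl(e^{KL^{d-2}\Lambda(X_L)}\bigr)\ge-I(f).
\end{equation}

If $I(f')<\infty$, then $|f'|=m$, and so
$\Lambda(f')=-\|f'-f\|_{L^2(B)}^2/(2m)$. Fix $b>0$ and let
$U'=U\cap\{\Lambda<b\}$. Every point of finite rate outside $U'$ has
$\Lambda\le-\eta^2/(2m)$. By Lemma~\ref{lem:upper} and the upper bound in
Varadhan's lemma, the contribution of $\{X_L\notin U'\}$ to the expectation
in \eqref{eq:tilt} has exponential rate at most $-K\eta^2/(2m)$.
Choose $K$ so that this is less than $-I(f)$. Then
\[
 \liminf_{L\to\infty}L^{2-d}\log\mu(X_L\in U)\ge-I(f)-Kb,
\]
and we let $b\downarrow0$.
\end{proof}

Theorem~\ref{thm:main} is thereby reduced to \eqref{eq:pole}.

\section{The stiffness as a weak-field limit}

The right side of \eqref{eq:pole} is the Goldstone propagator of spin-wave
theory. We derive it first at almost every temperature, where the errors
are summable over dyadic scales, and then use monotonicity in $\beta$.

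\begin{proposition}\label{prop:stiff}
For all but countably many $\beta>\beta_c$ there is
$\rho\in[\beta m^2,\beta]$ such that \eqref{eq:pole} holds for all $K>0$
and $\kappa\in\R^d$.
\end{proposition}

Call $\beta>\beta_c$ regular if $P(\beta+t)=P(\beta)+tP'(\beta)+O(t^2)$ as
$t\to0$. Since $P$ is convex, almost every $\beta>\beta_c$ is regular.

\begin{lemma}\label{lem:length}
Let $\beta$ be regular and $h$ small. Then $m(2h)\le m+Ch^{1/8}$.
For $N$ large enough in terms of $h$, every real $g$ with
$\|g\|_\infty\le h$ satisfies
\begin{equation}\label{eq:length}
 \Bigl|\av\bigl|\langle S_x\rangle_{N,(h,g)}\bigr|^2-m^2\Bigr|\le Ch^{1/16}.
\end{equation}
\end{lemma}
\begin{proof}
First let $H$ be any real field with $|H_x|\le2h$. Each $H_x$ is a sum of two
vectors of length $h$. So Lemma~\ref{lem:ginibre} applies, and the model
without phases has constant field $2h$.

The function $p_N(H)$ is convex in the inverse temperature. At $\beta$ and
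$\beta\pm\sqrt h$ it is within $3h$ of $P$ when $N$ is large.
Its derivative at $\beta$ is therefore $P'(\beta)+O(\sqrt h)$.
This applies also to the constant field. Writing $xy$ for the integer vector
$\one_x-\one_y$, we obtain
\[
 N^{-d}\sum_{y\sim z}\delta(yz)\le C\sqrt h,\qquad\delta(yz)\ge0.
\]
By Proposition~\ref{prop:inputs}(a) and $G_{N,2h}\ge0$, we have
$\Gamma_0(xy)\ge m_N(2h)^2\ge m^2/2$. By Lemma~\ref{lem:ginibre}(iii), the
ratio $\Gamma_A(xy)/\Gamma_0(xy)$ changes by at most $C\sqrt{\delta(yz)}$
when $y$ moves to a neighbor $z$. It equals one at $y=x$. Sum along a path of
length at most $dr$, average over translations, and use Cauchy--Schwarz.
This gives
\begin{equation}\label{eq:short}
 \av\langle|M_r|^2\rangle_{N,H}\ge m_N(2h)^2-Crh^{1/4}.
\end{equation}
Take $r=\lceil h^{-1/8}\rceil$. Apply \eqref{eq:short} to $H=(h',0)$, let
$N\to\infty$ and $h'\downarrow0$, and use \eqref{eq:GDmu}. We get
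$m(2h)^2\le m^2+Ch^{1/8}$, which is the first assertion.
Lemma~\ref{lem:ginibre}(i) gives $|\langle S_x\rangle_{N,H}|\le m_N(2h)$,
and so also the upper bound in \eqref{eq:length}.

Now let $H=(h,g)$ and $R=\lceil h^{-2/5}\rceil$. The density of
$\langle\cdot\rangle_{N,H}$ with respect to $\langle\cdot\rangle_{N,0}$ is at
most $e^{4hN^d}$. Lemma~\ref{lem:blocks} and Jensen's inequality yield
\[
 \av\langle|M_r-M_R|^2\rangle_{N,H}\le C(r^{2-d}+R^2h)\le Ch^{1/8}.
\]
Together with \eqref{eq:short}, this shows that
$\av\langle|M_R|^2\rangle_{N,H}\ge m^2-Ch^{1/16}$.
In Lemma~\ref{lem:LY}, take $v$ equal to $h$ times a coordinate vector on a
cube of side $R$ and zero elsewhere. The bound on the first Taylor
coefficient shows that each coordinate of $M_R$ has variance at most
$2/(hR^d)\le2h^{1/5}$. By convexity,
\[
 \av|\langle S_x\rangle_{N,H}|^2\ge\av|\langle M_R\rangle_{N,H}|^2
       \ge m^2-Ch^{1/16}.\qedhere
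\]
\end{proof}

Define $\psi_h(k)=m^2/\Gh_h(k)-mh$. The next lemma says that, on the scale
$h\asymp|k|^2$, this quantity hardly depends on $h$.

\begin{lemma}\label{lem:resolvent}
Let $\beta$ be regular and $a\ge1$. For small $h$, if $h\le h'\le ah$ and
$\omega(k)\le ah$, then
\[
 |\psi_h(k)-\psi_{h'}(k)|\le C_ah^{33/32}.
\]
\end{lemma}
\begin{proof}
Let $k$ be a small nonzero momentum of $\T_N$. Apply Lemma~\ref{lem:LY} with
$H=(h,0)$ and $v_x=(0,h\cos(k\cdot x))$, and put
$\Phi(t)=\av\,\zeta_x^+(t)\zeta_x^-(t)$. This function is even, and its $j$th
Taylor coefficient has modulus at most $4(j+1)$. For real $t$, it is the
average in \eqref{eq:length}. Thus, for large $N$ and $0<t\le1/2$,
\[
 t^2|\Phi''(0)|\le Ch^{1/16}+Ct^4 .
\]
The choice $t=h^{1/64}$ gives $|\Phi''(0)|\le Ch^{1/32}$.

We now compute this derivative. At $t=0$,
\[
 \partial_t\langle\sin\theta_x\rangle=h\Gh_{N,h}(k)\cos(k\cdot x),
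 \qquad
 \av\,\partial_t^2\langle\cos\theta_x\rangle
       =\tfrac12h^2\partial_h\Gh_{N,h}(k).
\]
The second identity follows by exchanging derivatives of
$p_N((h,s\cos(k\cdot x)))$, whose second derivative in $s$ at zero is
$\Gh_{N,h}(k)/2$. Consequently
$\Phi''(0)=h^2(m_N(h)\,\partial_h\Gh_{N,h}+\Gh_{N,h}^2)$, or
\[
 \partial_h\frac1{\Gh_{N,h}(k)}
   =\frac1{m_N(h)}\Bigl(1-\frac{\Phi''(0)}{(h\Gh_{N,h}(k))^2}\Bigr).
\]
In the stated range, \eqref{eq:twosided} bounds $h\Gh_{N,h}(k)$ below by a
positive constant depending on $a$. So the right side is bounded uniformly in
large $N$. For each fixed $h$, it equals $1/m+O(h^{1/32})$ once $N$ is large
enough. Integrate from $h$ to $h'$, approximate the given $k$ by nonzero torus
momenta, and let $N\to\infty$ using Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stiff}]
Let $\beta$ be regular. We begin with $k$ on the first coordinate axis, where
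the standard spectral representation applies. Put
$\gamma(j)=\sum_{x:\,x_1=j}G_h(x)$. The two kinds of reflection positivity
make the matrices $(\gamma(i+j))_{i,j\ge0}$ and $(\gamma(i+j+1))_{i,j\ge0}$
positive semidefinite. Since $\gamma$ is summable, it follows that
$\gamma(j)=\int_{[0,1)}\lambda^{|j|}\nu(d\lambda)$ for a positive measure
$\nu$. Hence
\[
 \Gh_h(k)=\int\frac{1-\lambda^2}{(1-\lambda)^2+\lambda\omega}\,\nu(d\lambda),
 \qquad\omega=\omega(k).
\]
A harmonic mean of positive affine functions is concave. So along the axis,
$\psi_h$ is a concave function of $\omega$, which we denote by
$\psi_h[\omega]$. Also $\psi_h[0]=m^2h/m(h)-mh=O(h^{9/8})$ by
Lemma~\ref{lem:length}.

Set $\varrho(\omega)=\psi_\omega[\omega]/\omega$. For
$\omega/2\le\omega'\le\omega$, concavity and Lemma~\ref{lem:resolvent} give
\[
 \varrho(\omega')\ge\varrho(\omega)-C\omega^{1/32}.
\]
Summing over dyadic scales extends this to all $0<\omega'\le\omega$, with a
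larger $C$. By \eqref{eq:twosided} and $m\le m(h)$, we have
$-m\le\varrho\le\beta$. Therefore $\varrho(\omega)$ has a limit
$\rho\le\beta$ as $\omega\downarrow0$.

For general directions, let $h=K/L^2$ and consider
\[
 \chi_{L,K}(\kappa)=\frac{h\Gh_h(\kappa/L)}{m(h)}
   =\frac m{m(h)}\cdot\frac{mK}{mK+L^2\psi_h(\kappa/L)} .
\]
This is a characteristic function, because $G_h\ge0$. The lower bound in
\eqref{eq:twosided} shows that the corresponding laws are tight as
$L\to\infty$ and that every limit of $\chi_{L,K}$ is positive. Any sequence
thus has a subsequence along which $L^2\psi_{1/L^2}(\kappa/L)$ converges to a
continuous function $\Psi(\kappa)\ge0$ with $\Psi(0)=0$.
By Lemma~\ref{lem:resolvent}, $L^2\psi_{K/L^2}(\kappa/L)$ has the same limit
for every $K$, and $\Psi(\kappa)=\rho|\kappa|^2$ on the coordinate axes.

It follows that $mK/(mK+\Psi)$ is a characteristic function for every $K>0$.
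So is $e^{-t\Psi}=\lim_j(1+t\Psi/j)^{-j}$ for every $t>0$. Thus $e^{-\Psi}$
is the characteristic function of an infinitely divisible law whose
coordinates are Gaussian. By uniqueness in the L\'evy--Khintchine formula, its
L\'evy measure gives no mass to any set $\{y_j\ne0\}$, and therefore vanishes.
Hence $\Psi$ is a quadratic form. It is invariant under coordinate
reflections, so $\Psi(\kappa)=\rho|\kappa|^2$ everywhere. This proves
\eqref{eq:pole} at regular $\beta$. The upper bound in \eqref{eq:twosided},
with $K\downarrow0$, gives $\rho\ge\beta m^2$.

It remains to pass to the other temperatures. By
Lemma~\ref{lem:ginibre}(i), $F_h(\alpha)$ is nondecreasing in $\beta$, and
hence so is $\Sigma_h(k)$. Letting $K\to\infty$ in \eqref{eq:sigma} shows that
$\rho$ is nondecreasing on the dense set of regular $\beta$. Extend it to a
nondecreasing function on $(\beta_c,\infty)$. Outside a countable set, both
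$m$ and $\rho$ are continuous. At such a point, comparison with regular values
on either side proves the limit in \eqref{eq:sigma}, which is equivalent to
\eqref{eq:pole}. The bounds on $\rho$ pass to the limit as well.
\end{proof}

\section{Further questions}

The countable exceptional set consists of possible jumps of $P'$, $m$ and
$\rho$. We expect it to be empty, but the argument above does not show this.

Theorem~\ref{thm:main} concerns the infinite-volume state. The helicity
modulus of~\cite{FBJ} is defined through twisted boundary conditions in a
finite box. Proving that it exists and equals $\rho$ would call for a version
of \eqref{eq:pole} on a torus of side $L$. On the torus one would also expect
profiles with nonzero winding around its cycles.

For spins in $S^{n-1}$ with $n\ge3$, the natural rate function is the
harmonic map energy. Reflection positivity remains available, but the
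duplication argument of Lemma~\ref{lem:ginibre} uses the group structure of the
circle. The case $n=3$ has an additional feature: maps of finite energy can
have topological singularities, and one must decide whether these cost more
than their Dirichlet energy.

\begin{thebibliography}{99}
\bibitem{BOC} T.~Balaban and M.~O'Carroll, Low temperature properties for
correlation functions in classical $N$-vector spin models,
\emph{Comm. Math. Phys.} 199 (1999).
\bibitem{BZ} F.~Bethuel and X.~Zheng, Density of smooth functions between two
manifolds in Sobolev spaces, \emph{J. Funct. Anal.} 80 (1988).
\bibitem{Bod} T.~Bodineau, The Wulff construction in three and more dimensions,
\emph{Comm. Math. Phys.} 207 (1999).
\bibitem{BD} E.~Bolthausen and J.-D.~Deuschel, Critical large deviations for
Gaussian fields in the phase transition regime, I, \emph{Ann. Probab.} 21 (1993).
\bibitem{CP} R.~Cerf and \'A.~Pisztora, On the Wulff crystal in the Ising model,
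\emph{Ann. Probab.} 28 (2000).
\bibitem{DKS} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman, \emph{Wulff
Construction: A Global Shape from Local Interaction}, Amer. Math. Soc., 1992.
\bibitem{Dun} F.~Dunlop, Zeros of the partition function and Gaussian
inequalities for the plane rotator model, \emph{J. Stat. Phys.} 21 (1979).
\bibitem{FBJ} M.~E.~Fisher, M.~N.~Barber and D.~Jasnow, Helicity modulus,
superfluidity, and scaling in isotropic systems, \emph{Phys. Rev. A} 8 (1973).
\bibitem{FO} H.~F\"ollmer and S.~Orey, Large deviations for the empirical field
of a Gibbs measure, \emph{Ann. Probab.} 16 (1988).
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, Phase
transitions and reflection positivity. I, \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{FP} J.~Fr\"ohlich and C.-E.~Pfister, Spin waves, vortices, and the
structure of equilibrium states in the classical XY model,
\emph{Comm. Math. Phys.} 89 (1983).
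\bibitem{FR} J.~Fr\"ohlich and P.-F.~Rodriguez, Some applications of the
Lee--Yang theorem, \emph{J. Math. Phys.} 53 (2012).
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{Gin} J.~Ginibre, General formulation of Griffiths' inequalities,
\emph{Comm. Math. Phys.} 16 (1970).
\bibitem{LS} E.~H.~Lieb and A.~D.~Sokal, A general Lee--Yang theorem for
one-component and multicomponent ferromagnets, \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{Mer} N.~D.~Mermin, Absence of ordering in certain classical systems,
\emph{J. Math. Phys.} 8 (1967).
\bibitem{MMP} A.~Messager, S.~Miracle-Sol\'e and C.-E.~Pfister, Correlation
inequalities and uniqueness of the equilibrium state for the plane rotator
ferromagnetic model, \emph{Comm. Math. Phys.} 58 (1978).
\bibitem{Oll} S.~Olla, Large deviations for Gibbs random fields,
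\emph{Probab. Theory Related Fields} 77 (1988).
\bibitem{Pat} A.~E.~Patrick, Large deviations in the spherical model: the rate
functions, arXiv:1204.2223.
\bibitem{Pei} Y.~R.~Pei, Macroscopic freezing of a vector Gaussian free field
conditioned to avoid a ball, arXiv preprint, September 2026.
\bibitem{RSD} O.~Regev and N.~Stephens-Davidowitz, An inequality for Gaussians
on lattices, \emph{SIAM J. Discrete Math.} 31 (2017).
\bibitem{DW} P.~Dario and W.~Wu, Massless phases for the Villain model in
$d\ge3$, \emph{Ast\'erisque} 447 (2024).
\end{thebibliography}

\end{document}
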